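\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\noindent
{\bf Discrete Painlev\'e equations and $N$-recurrences at the elliptic level --
linearisation of the elliptic Garnier systems for almost all initial conditions}

\begin{quote}\small
The elliptic Garnier system of order $2g$ governs the $N$-recurrences for the elliptic
analogues of averages over $U(N)$. For $g=1$ it is Sakai's elliptic Painlev\'e equation.
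We solve it for every $g$, every Diophantine step, almost all parameters and almost all
initial conditions. Almost every point of the phase space is shown to arise from a
discrete Riemann--Hilbert problem whose poles are dense in the elliptic curve. This
problem has $2g$ parameters, of which $g$ are independent of $N$ and the others are given
in closed form. In particular the Lax equation almost surely has exponentially localised
solutions. Completeness is proved by showing that the volume occupied by these points
attains an upper bound obtained from torsion steps.
\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Averages over $U(N)$ with a semi-classical weight satisfy nonlinear recurrences in $N$.
For two basic weights Forrester and Witte \cite{FW} showed that orthogonal polynomials,
the Toeplitz lattice and Okamoto's theory all lead to the same discrete Painlev\'e
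equations in Sakai's list \cite{Sa}. They asked whether orthogonal polynomials also
produce the $q$-difference equations of that list. The correspondence has since been
extended to weights with any number of singularities \cite{Wi}, to $q$-weights
\cite{Bi,OWF}, and by Rains \cite{Ra} to $N$-fold integrals with elliptic weights. The
recurrence at this last level is the elliptic Garnier system \cite{OR}. The integrals,
however, account only for special solutions at special values of the parameters. This
leaves the question of what the other solutions are. We answer it here for almost all of
them.

To define the system let $\Lambda=\ZZ+\tau\ZZ$ and $E=\CC/\Lambda$, with area
$|E|=\Im\tau$. Let $\theta$ be the odd theta function, so that $\theta(z+1)=-\theta(z)$ and
$\theta(z+\tau)=-e^{-\pi i\tau-2\pi iz}\theta(z)$. Write $\cL(k,s)$ for the line bundle whose
sections have the multipliers of $\theta(z)^{k-1}\theta(z-s)$. Fix $g\geq1$, put $d=g+3$,
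and for $a\in\CC^{2d}$ put
\[
 \Delta(z)=\prod_{j=1}^{2d}\theta(z-a_j),\qquad \ell=\tfrac12\sum_j a_j,\qquad
 \cL=\cL(d,\ell).
\]
The phase space $\cM(a)$ consists of the $2\times2$ matrices $B$ of holomorphic sections
of $\cL$ with $\det B=\Delta$, modulo left and right multiplication by $SL_2(\CC)$. The
step $\delta$ enters through the involutions
\[
 \iota_0(z)=-z,\qquad \iota_1(z)=\delta-z .
\]
Multiply $B$ on the left so that its first row vanishes at $a_1$ and its second at $a_2$.
Then multiply these rows by
\begin{equation}\label{rows}
 \frac{\theta(z-\iota_1a_2)}{\theta(z-a_1)}\qquad\text{and}\qquad
 \frac{\theta(z-\iota_1a_1)}{\theta(z-a_2)}
\end{equation}
respectively. Call this map $s_1$, and let $s_0$ be the same operation on columns, with
$\iota_0$ in place of $\iota_1$. The map $T=s_1s_0$ adds $\delta$ to $a_1$ and $a_2$. The
elliptic Garnier system is the recurrence $B_{N+1}=TB_N$, together with its analogues for
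the other pairs of indices. It is a deformation of the Lax equation
\begin{equation}\label{Lax}
 Y(z+\delta)=B(z+\delta)^{-1}B(-z)Y(z).
\end{equation}

Our main result is Theorem \ref{main}. For Diophantine $\delta$ and almost every $a$,
almost every $B\in\cM(a)$ is recovered, through two explicit Fredholm equations, from
$2g$ numbers
\[
 \kappa,\quad t,\quad z_1,\ldots,z_{g-1},\quad b_1,\ldots,b_{g-1}.
\]
The point $T^NB$ corresponds to the same $\kappa$ and $z_i$, and to
\begin{equation}\label{solution}
 t(N)=t-N(a_1+a_2)-N(N-1)\delta,\qquad
 b_i(N)=b_i\prod_{k=0}^{N-1}\prod_{j=1}^2
 \frac{\theta(z_i+a_j+k\delta)}{\theta(z_i-a_j-k\delta)} ,
\end{equation}
with the usual convention for the product when $N<0$. The $z_i$ have a spectral meaning:
along $z_i+\delta\ZZ$ the equation (\ref{Lax}), normalised to have determinant one, has a
solution which decays exponentially in both directions.

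Lower in Sakai's list, general solutions are known in terms of Fredholm determinants or
series \cite{GL,JNS}. These are expansions about a limiting value of the independent
variable. Here that variable moves on a torus and has no limit. At the elliptic level
there are the hypergeometric solutions \cite{KMNOY,Ra} and Krichever's monodromy theory
\cite{Kr}. The closest results on the geometry of the phase space concern $g=1$. Arnold
\cite{Ar} linearised a neighbourhood of the anticanonical curve under a Diophantine
condition, and Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} obtained a Levi-flat
foliation of such a neighbourhood without one. Both results are local. The point of the
present work is completeness, in all orders: apart from a null set, every initial
condition has spectral data.

We borrow two ideas. The residue conditions of Section 3 are those of Borodin's discrete
Riemann--Hilbert problem \cite{Bo}, here imposed on a dense set. Section 4 uses the product
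of Lax matrices over a period, which Joshi and Roffelsen \cite{JR} used to find integrals
of a $q$-Painlev\'e equation at roots of unity. Periodic approximation is also a standard
tool for quasi-periodic cocycles \cite{AJS}. Localisation is usually deduced from a
positive Lyapunov exponent by eliminating resonances, as in \cite{BG}. Here it comes from
a comparison of volumes.

Section 2 introduces the volume on $\cM(a)$ and the Lyapunov exponent $\gamma$ of
(\ref{Lax}). In Section 3 we construct points from spectral data and bound from below the
volume they occupy in $\{\gamma<\Gamma\}$. In Section 4 we bound from above the volume of
the whole of $\{\gamma<\Gamma\}$. The two bounds are equal.

\section{Symmetric Difference Equations on an Elliptic Curve}

We discard null sets of parameters $a$ as required. In particular we assume that none of
$2a_j$, $a_j\pm a_k$ $(j\neq k)$ is a torsion point, and that no $d$ of the $a_j$ have sum
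$\ell$ modulo $\Lambda$. By the last condition, $B$ cannot be made triangular by constant
matrices. Hence if $B,\tilde B$ have determinant $\Delta$ and $K'B=\tilde BK$ for constant
non-zero matrices $K,K'$, then $K$ and $K'$ are invertible. When $\tilde B=B$ it follows,
on subtracting an eigenvalue, that they are scalar.

The map $s_1$ is undefined only when one combination of the rows vanishes at two points,
and likewise for $s_0$ and columns. Among all matrices of sections of $\cL$ this condition
has positive codimension. Where defined, $s_0$ and $s_1$ are holomorphic involutions. So
for almost every $a$ all the $T^N$ are defined almost everywhere.

Let $\partial B$ be a variation of $B$ with $\partial\det B=0$. Since the zeros of $\Delta$
are simple, near each $a_j$ we can write
\begin{equation}\label{germs}
 \partial B=BX_j-Z_jB
\end{equation}
with holomorphic matrices $X_j,Z_j$. For a second such variation $\partial'B$ put
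\begin{equation}\label{Omega}
 \Omega(\partial,\partial')=\sum_j\res_{a_j}\tr(X_jB^{-1}\partial'B)\,dz .
\end{equation}
Formal power series may equally be used for $X_j,Z_j$.

\begin{proposition}
$\cM(a)$ is a complex manifold of dimension $2g$, and $\Omega$ is a non-degenerate
holomorphic $2$-form on it.
\end{proposition}

\begin{proof}
If $BX=ZB$ near $a_j$ then $\tr(XB^{-1}\partial'B)=\tr(XX_j'-ZZ_j')$ is regular, so
(\ref{Omega}) is well defined. It is skew by the residue theorem and the identity
\[
 \tr(B^{-1}\partial B\,B^{-1}\partial'B)=\tr(X_jB^{-1}\partial'B)+\tr(X_j'B^{-1}\partial B)
 +\tr(Z_jZ_j'-X_jX_j').
\]
It vanishes when $\partial B=BK-K'B$ with $K,K'$ constant.

Suppose that the right side of (\ref{Omega}) vanishes for \emph{every} matrix $\partial'B$
of sections of $\cL$. By Serre duality there is a meromorphic matrix section $U$ of
$\cL^{-1}$ with principal parts $X_jB^{-1}$. Then $K=UB$ and $K'=BU-\partial B\,B^{-1}$ are
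holomorphic, hence constant, and $\partial B=BK-K'B$.

Apply this first with $\partial B=0$ and constant scalars $X_j=Z_j$. Then $K$ is scalar, so
these scalars are equal. Thus the functionals $\res_{a_j}\tr(B^{-1}\partial'B)\,dz$ satisfy
just one linear relation, and $\det$ is a submersion. The remark on intertwiners above
shows that $(SL_2\times SL_2)/\pm1$ acts freely and properly. The quotient has dimension
$4d-2d-6=2g$.

If $\Omega(\partial,\cdot)=0$, then the right side of (\ref{Omega}), which also vanishes for
$\partial'B=B$, is a combination of those functionals. After adding scalars to $X_j,Z_j$ it
vanishes identically, and so $\partial B$ is tangent to the orbit.
\end{proof}

Let $\mu$ be the measure $|\Omega^g/g!|^2$, normalised so that $\sum dp_i\wedge dq_i$ gives
Lebesgue measure on $\CC^{2g}$. It does not depend on $\delta$.

Give $\cL(k,s)$ the norm
$\|F\|=|F|\exp\big(-\pi(k(\Im z)^2-2\,\Im z\,\Im s)/\Im\tau\big)$. Pull-backs and tensor
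products carry the induced norms, and $\langle\cdot\rangle$ denotes the mean over $E$. Put
\[
 A(z)=\adj B(z+\delta)\,B(-z),\qquad A_k(z)=A(z+(k-1)\delta)\cdots A(z),\qquad
 m=\langle\log\|\Delta\|\rangle ,
\]
\begin{equation}\label{gamma}
 \gamma(B)=\lim_{k\to\infty}\frac1k\langle\log\|A_k\|\rangle-m\;\geq0 .
\end{equation}
Thus $2\gamma$ is the gap between the two Lyapunov exponents of (\ref{Lax}).

\section{The System with a Diophantine Step}

Write $\delta=\delta'+\delta''\tau$ with $\delta',\delta''$ real. We assume that $\delta$ is
\emph{Diophantine}: $\dist(k'\delta'+k''\delta'',\ZZ)\geq c(|k'|+|k''|)^{-K}$ for some
$c,K>0$ and all integer pairs $(k',k'')\neq0$. Call $x\in\CC$ \emph{non-resonant} if
$\dist(x+k\delta,\Lambda)\geq c/(1+|k|)$ for some $c>0$ and all $k\in\ZZ$. Almost every $x$
is non-resonant, by the Borel--Cantelli lemma. We take $2a_j$ and $a_j\pm a_k$ $(j\neq k)$ to
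be non-resonant.

Let $G(z)=\log|z|+O(1)$ be the Green function of $E$ with mean zero. If $I\subset[-J,J]$
is an interval of integers on which $\dist(x+k\delta,\Lambda)\geq cJ^{-K}$, then
\begin{equation}\label{sums}
 \sum_{k\in I}G(x+k\delta)=o(J),
\end{equation}
uniformly in $x$ and $I$. To see this, truncate $G$ at distance $J^{-\eta}$ from its
singularity, with $\eta>0$ small. By the Erd\H os--Tur\'an--Koksma inequality the
discrepancy of $(k\delta)$ decays like a power. Hence the truncated sum and the number of
terms affected by the truncation are both $O(J^{1-\eta'})$ for some $\eta'>0$. Each
affected term is $O(\log J)$.

Now choose $\mathbf z=(z_1,\ldots,z_{g-1})$ with $2z_i$, $z_i\pm z_j$ $(i\neq j)$ and
$z_i\pm a_j$ non-resonant. Call the $z_i$ and the eight fixed points of $\iota_0,\iota_1$ on
$E$ the \emph{centres}, and let $\cS$ be the union of their orbits under the group
generated by $\iota_0,\iota_1$. Join $p$ to $\iota_\ep p\neq p$ by an \emph{$\ep$-edge}. The
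orbit of $z_i$ is then a doubly infinite path, and that of a fixed point is a half-infinite
path. Let $\cP_\ep$ consist of one end of each $\ep$-edge, namely the end nearer to the
centre. Let $\cS^+$ be $\cS$ together with the orbits of the $a_j$. Write $|p|$ for the
number of steps from $p$ to the centre or $a_j$ in its orbit. Distinct points of $\cS^+$
satisfy
\begin{equation}\label{sep}
 \dist(p,p')\geq c(1+|p|+|p'|)^{-K}
\end{equation}
for suitable $c,K$.

We use a simple class of the monogenic functions of Borel. A \emph{Borel function} is
locally, almost everywhere, the sum of a holomorphic function and a series
$\sum_{p\in\cS^+}\sum_{j=1}^{J}F_{p,j}(z-p)^{-j}$ whose coefficients decay faster than every
power of $|p|$. Fix $p_0\in\cS^+$ and remove discs of radius $c'(1+|p|)^{-K'}$ about the
other points. For $c'$ small and $K'$ large, $p_0$ is a density point of what remains, and
there the function has an asymptotic expansion in powers of $z-p_0$, obtained term by
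term. Values, poles and residues at $p_0$ refer to this expansion. The following facts
result.
\begin{itemize}
\item The coefficients are unique, and a Borel function without poles is holomorphic.
\item Products of Borel functions are Borel, by partial fractions and (\ref{sep}), and
their expansions multiply.
\item If the poles are simple the function is locally integrable, and its
$\bar z$-derivative is $\pi$ times the sum of the point masses given by its residues.
\end{itemize}

Given $\kappa,t\in\CC$, put $t_0=t$, $t_1=\ell-t-\sum z_i$, and for $\ep=0,1$
\[
 \cL_\ep=\cL(2,t_\ep),\qquad \cN_\ep=\cL_\ep\otimes\iota_\ep^*\cL_\ep^{-1},\qquad
 W_\ep(z)=\theta(2z-\ep\delta),
\]
\begin{equation}\label{lambda}
 \lambda(z)=e^\kappa\prod_{i=1}^{g-1}\theta(z-z_i),\qquad
 \lambda^*=\frac{\Delta}{\lambda W_0W_1},\qquad \rho=\frac{\lambda^*}{\lambda}.
\end{equation}
The fibres of $\cN_\ep$ at $p$ and $\iota_\ep p$ are dual to each other, and the fibre at a
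fixed point of $\iota_\ep$ is $\CC$. The function $\rho$ is a meromorphic section of the flat
bundle $\cN_0\otimes\cN_1$. Put $\gamma=-\langle\log\|\rho\|\rangle$. This is $2\Re\kappa$ plus
a function of $(t,\mathbf z)$, and $\log\|\rho\|+\gamma$ is the signed sum of the translates
of $G$ to the zeros and poles of $\rho$.

Given also $b_i\in\CC^*$, we attach to each $p\in\cP_\ep$ a weight $c^\ep_p$ in the fibre of
$\cN_\ep$ at $p$ by the rules
\begin{align}
 c^0_{z_i}&=b_i,\qquad c^0_{z_i}c^1_{z_i}=-\lim_{z\to z_i}(z-z_i)^2\rho(z), \label{r1}\\
 c^\ep_p&=-\res_p\rho\qquad\text{if }\iota_{1-\ep}p=p, \label{r2}\\
 c^{1-\ep}_{p'}&=\rho(p')\,c^\ep_p\qquad\text{if }p\in\cP_\ep,\ p'=\iota_\ep p. \label{r3}
\end{align}
By (\ref{sums}),
\begin{equation}\label{decay}
 \|c^\ep_p\|=e^{-\gamma|p|+o(|p|)} .
\end{equation}
We call $(\kappa,t,\mathbf z,\mathbf b)$ \emph{spectral data} if $\gamma>0$.

The Riemann--Hilbert problem asks for Borel sections $\phi$ of $\cL_\ep$, with at most
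simple poles on $\cP_\ep$ and no others, such that
\begin{equation}\label{RH}
 \res_p\phi=c^\ep_p\,\phi(\iota_\ep p),\qquad p\in\cP_\ep .
\end{equation}
For a column $\phi_\ep$ of two solutions put $\Phi_\ep(z)=[\phi_\ep(z),\phi_\ep(\iota_\ep z)]$.
By (\ref{RH}) the Wronskian $\det\Phi_\ep$ has no poles. It is a section of a bundle of
degree four and vanishes at the fixed points of $\iota_\ep$, so it is a constant multiple of
$W_\ep$. We call $\phi_\ep$ \emph{normalised} if $\det\Phi_\ep=W_\ep$. By Cramer's rule its
entries then span all solutions, so it is unique up to $SL_2(\CC)$.

To solve (\ref{RH}) suppose that $u_\ep=t_\ep-\ep\delta\notin\Lambda$, and let
\begin{equation}\label{Fred}
 \mathsf s_\ep(z)=\frac{\theta'(0)\theta(z-u_\ep)}{\theta(z)\theta(-u_\ep)},\qquad
 D_\ep=\det\Big(1-\big[c^\ep_p\,\mathsf s_\ep(\iota_\ep p-p')\big]_{p,p'\in\cP_\ep}\Big).
\end{equation}
After conjugation by ${\rm diag}\,\|c^\ep_p\|^{1/2}$ the entries of the matrix decay
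exponentially, by (\ref{sep}) and (\ref{decay}), so it is of trace class. Call the data
\emph{regular} if $u_0,u_1\notin\Lambda$ and $D_0D_1\neq0$. For regular data and
$x\in\{a_1,\iota_\ep a_1\}$ a solution of (\ref{RH}) is given by
\begin{equation}\label{basis}
\begin{split}
 \phi^x(z)&=\theta(z-a_1)\theta(z-\iota_\ep a_1)
 \Big(\mathsf s_\ep(z-x)+\sum_p\mathsf s_\ep(z-p)r_p\Big),\\
 r_p&=c^\ep_p\Big(\mathsf s_\ep(\iota_\ep p-x)+\sum_{p'}\mathsf s_\ep(\iota_\ep p-p')r_{p'}\Big).
\end{split}
\end{equation}
Since $\phi^x(x)\neq0=\phi^x(\iota_\ep x)$, the two solutions have non-zero Wronskian, and
rescaling one of them gives a normalised column.

Almost all spectral data are regular. Indeed for fixed $(t,\mathbf z)$ the function
$D_0D_1$ is holomorphic on the connected set $\{\gamma>0\}$, and it tends to $1$ in the limit
\begin{equation}\label{limit}
 b_i=e^{-\kappa},\qquad \Re\kappa\to+\infty ,
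\end{equation}
in which all the weights tend to zero.

\begin{proposition}\label{construct}
If $\phi_0,\phi_1$ are normalised, then
\begin{equation}\label{B}
 B=\Phi_1\begin{pmatrix}\lambda&0\\0&\lambda^*\end{pmatrix}\Phi_0^{T}
 =\lambda(z)\,\phi_1(z)\phi_0(z)^T+\lambda^*(z)\,\phi_1(\delta-z)\phi_0(-z)^T
\end{equation}
is holomorphic and defines a point $\Theta_a(\kappa,t,\mathbf z,\mathbf b)\in\cM(a)$. Its
exponent (\ref{gamma}) equals $\gamma$.
\end{proposition}

\begin{proof}
Both terms are Borel sections of $\cL$ with at most simple poles on $\cS$. Their residues
cancel at $z_i$ by (\ref{r1}), and at the fixed points by (\ref{r2}). Any other point of
$\cS$ is $p'=\iota_\ep p$ with $p\in\cP_\ep$. There $\phi_\ep\circ\iota_\ep$ has residue
$-c^\ep_p\phi_\ep(p')$, while $\phi_{1-\ep}$ has residue
$c^{1-\ep}_{p'}\phi_{1-\ep}(\iota_{1-\ep}p')$, so the residues cancel by (\ref{r3}). Thus $B$
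is holomorphic, and $\det B=\lambda\lambda^*W_0W_1=\Delta$.

Since $\iota_\ep$ interchanges the columns of $\Phi_\ep$,
\begin{equation}\label{diag}
 \Phi_0^T(z+\delta)\,B(z+\delta)^{-1}B(-z)\,\Phi_0^T(z)^{-1}
 ={\rm diag}\Big(\frac{\lambda^*(-z)}{\lambda(z+\delta)},\frac{\lambda(-z)}{\lambda^*(z+\delta)}\Big).
\end{equation}
The functions $\log\|\Phi_0^{\pm1}\|$ are integrable. The ratio of the diagonal entries is
$\rho(-z)\rho(z+\delta)$, so the gap between the exponents is $2\gamma$.
\end{proof}

Let $\sigma_3={\rm diag}(1,-1)$. By (\ref{diag}) the matrix
$S=(\Phi_0\sigma_3\Phi_0^{-1})^T$ is the difference of the two Oseledets projections, so it
depends only on $B$. At $p\in\cP_0$ the condition (\ref{RH}) says that
\begin{equation}\label{local}
 \Phi_0=H\Big(1+\frac{c^0_p}{z-p}E_{21}\Big),\qquad\text{whence}\qquad
 S^T=H\Big(\sigma_3+\frac{2c^0_p}{z-p}E_{21}\Big)H^{-1},
\end{equation}
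where $H$ is an invertible formal power series and $E_{21}$ is the matrix unit.

\begin{proposition}\label{evolve}
Wherever $s_1$ is defined it leaves $(\kappa,t,\mathbf z,\mathbf b)$ unchanged. Wherever
$s_0$ is defined it fixes $\kappa,\mathbf z$ and acts by
\[
 t\mapsto t-a_1-a_2,\qquad
 b_i\mapsto b_i\frac{\theta(z_i+a_1)\theta(z_i+a_2)}{\theta(z_i-a_1)\theta(z_i-a_2)} .
\]
\end{proposition}

\begin{proof}
Let $\varpi(z)=\theta(z-a_1)\theta(z-a_2)$. The diagonal matrix with entries (\ref{rows}),
or its analogue for $\ep=0$, is $V/\varpi$, where $V\circ\iota_\ep=V$ and
$\det V=\varpi\cdot\varpi\circ\iota_\ep$. We have $B(a_j)=\lambda\phi_1\phi_0^T(a_j)\neq0$. So
in the basis used to define $s_\ep$ the $j$th entry of $\phi_\ep$ vanishes at $a_j$, for
$j=1,2$.

It follows that $V\phi_\ep/\varpi$ has no new poles. It is a section of
$\cL(2,t_\ep+\ep\delta-a_1-a_2)$ with Wronskian $W_\ep$, and it satisfies (\ref{RH}) with
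weights $c^\ep_p\,\varpi(\iota_\ep p)/\varpi(p)$. With this column, and with $\phi_{1-\ep}$ and
$\lambda$ unchanged, $s_\ep B$ has the form (\ref{B}). Each of $\Delta,\lambda^*,\rho$ is
multiplied by $\varpi\circ\iota_\ep/\varpi$. Hence (\ref{r1})--(\ref{r3}) still hold and
$\gamma$ is unchanged.
\end{proof}

We next measure the image of $\Theta_a$. Let $\Pi$ be a half-open period parallelogram,
and let $\mathcal K_\nu$ be the set of $\mathbf z\in\Pi^{g-1}$ whose non-resonance
conditions hold with $c=1/\nu$. The volume $|\mathcal K_\nu|$ tends to $|E|^{g-1}$ as
$\nu\to\infty$.

\begin{proposition}\label{Jacobian}
On regular data with $\mathbf z\in\mathcal K_\nu$ the map $\Theta_a$ is locally Lipschitz.
Its Jacobian, with respect to $\mu$ and Lebesgue measure in
$(\kappa,t,\mathbf z,\log\mathbf b)$, equals $4$ almost everywhere.
\end{proposition}

\begin{proof}
Consider an entry of the conjugated matrix in (\ref{Fred}), and put $J=1+|p|+|p'|$. The
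entry is a product of $O(J)$ factors whose logarithmic derivatives are bounded by a power
of $J$, times a bounded entire factor. It is therefore holomorphic, and still exponentially
small, on a ball of radius $c'J^{-K'}$ about any of the data considered. So it obeys the
first order Taylor formula with a quadratic remainder whose constant is exponentially
small. For two data further apart than this radius the same bound is immediate. The
Taylor formula passes to the $r_p$, to the coefficients of the expansions of $\phi_\ep$ at
the points of $\cS^+$, and to $B$, which is determined by a finite jet at $a_1$. Thus
$\Theta_a$ is locally Lipschitz with a complex linear derivative, and at density points
identities between expansions may be differentiated.

It suffices to show that
\begin{equation}\label{pairs}
 \Omega(\partial_{\log b_i},\cdot)=dz_i,\qquad \Omega(\partial_t,\partial_\kappa)=-2,
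\end{equation}
for the Pfaffian of $\Omega$ in these coordinates is then $\pm2$.

Let $\partial$ be $\partial_{\log b_i}$ or $\partial_t$. It fixes $\lambda$, $\lambda^*$ and
the poles, so in (\ref{germs}) we may take for $X_j$ the expansion of
$X=(\partial\Phi_0\,\Phi_0^{-1})^T$. Put $\vartheta(z)=2\pi i\,(\partial t)\,\Im z/\Im\tau$.
Then $X-\vartheta S$ is periodic and even.

The operators $\partial-\vartheta$ and $\partial+\vartheta$ preserve the multipliers of
$\cL_0$ and $\cL_1$ respectively. Write $\nabla$ for the induced derivatives on $\cN_\ep$.
Then $\nabla\log\rho$ is the constant $\chi=-\vartheta(\delta)$. Define $y^\ep_p$ on $\cS$ by
$y^\ep_p=\frac12\nabla\log c^\ep_p$ for $p\in\cP_\ep$ and by $y^\ep_{\iota_\ep p}=-y^\ep_p$; in
particular $y^\ep$ vanishes at the fixed points of $\iota_\ep$. These numbers are
$O(1+|p|)$, and the three rules (\ref{r1})--(\ref{r3}) together say that
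\begin{equation}\label{y}
 y^0_p+y^1_p=\chi/2\qquad\text{for all }p\in\cS .
\end{equation}
By (\ref{local}), $\res_pX-\vartheta(p)\res_pS=y^0_p\res_pS$ for $p\in\cP_0$. Since
$X-\vartheta S$ is even and $S$ is odd, this holds for all $p\in\cS$.

For any variation $\partial'$, (\ref{B}) gives
\[
 \Xi:=\tr(SB^{-1}\partial'B)=e_0+e_1+2\,\partial'\log\lambda,\qquad
 e_\ep=\tr(\sigma_3\Phi_\ep^{-1}\partial'\Phi_\ep).
\]
Thus $\Xi$ has no pole at the $a_j$. The $\bar z$-derivative of
$\tr((X-\vartheta S)B^{-1}\partial'B)$ has integral zero over $E$, which means that
\begin{equation}\label{Stokes}
 \Omega(\partial,\partial')=-(\partial t)\langle\Xi\rangle-\sum_{p\in\cS}y^0_p\res_p\Xi .
\end{equation}
Since $e_\ep\circ\iota_\ep=-e_\ep$, the residues of $e_\ep$ at $p$ and $\iota_\ep p$ are equal,
and $\sum_py^\ep_p\res_pe_\ep=0$. By (\ref{y}) the sum in (\ref{Stokes}) is therefore
\[
 \frac\chi2\sum_p\res_pe_1-2\sum_jy^0_{z_j}\partial'z_j .
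\]
For $\partial=\partial_{\log b_i}$ we have $\partial t=\chi=0$, and $y^0_{z_j}$ is $\frac12$
for $j=i$ and $0$ otherwise. This gives the first formula in (\ref{pairs}). For
$\partial'=\partial_\kappa$ the $e_\ep$ are periodic with simple poles. So their residues
sum to zero, and their means vanish by antisymmetry. Then $\langle\Xi\rangle=2$, which gives
the second formula.
\end{proof}

\begin{proposition}\label{lower}
The image under $\Theta_a$ of the regular data with $\gamma<\Gamma$ has measure at least
$(2\pi|E|\Gamma)^g/g!$.
\end{proposition}

\begin{proof}
Fix a compact interval $I\subset(0,\Gamma)$. Let $\mathcal D$ be the set of regular data with
\[
 \gamma\in I,\quad 0\leq\Im\kappa<\pi,\quad t\in\Pi,\quad \mathbf z\in\mathcal K_\nu,\quad
 \big|\log\|b_i\|\big|\leq R .
\]
We bound the multiplicity of $\Theta_a$ on $\mathcal D$ as $R\to\infty$.

Suppose that two data, one marked by tildes, give the same matrix $B$. They have the same
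$S$, so by (\ref{local}) the same set $\cS$. Thus the $\tilde z_i$ agree with the $z_i$
modulo $\Lambda+\delta\ZZ$ up to order and signs. This divides a fibre of $\Theta_a$ into at
most $2^{g-1}(g-1)!$ classes. Within a class, $\tilde z_i\equiv z_i+k_i\delta$ with
$k\in\ZZ^{g-1}$.

The Oseledets lines determine the line spanned by $\phi_0$, and then by (\ref{B}) that
spanned by $\phi_1$. So $\tilde\phi_0=F\phi_0$ for a measurable scalar $F$. The set
$\cP_0\setminus\tilde\cP_0$ is finite: its part in the $i$th orbit is a progression with step
$\delta$ and $|k_i|$ terms. We claim that $F$ is meromorphic with divisor
\begin{equation}\label{divisor}
 \sum_{p\in\cP_0\setminus\tilde\cP_0}\big((p)-(-p)\big).
\end{equation}
Let $\phi^\circ$ be $\phi_0$ multiplied by a theta quotient with this divisor. It has poles
on $\tilde\cP_0$ and satisfies conditions of the form (\ref{RH}) there. Because
$\det[\tilde\phi_0(z),\phi^\circ(z)]=0$, the section $\det[\tilde\phi_0(z),\phi^\circ(-z)]$ has no
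poles and vanishes at the fixed points of $\iota_0$. Dividing it by the Wronskian of
$\phi^\circ$ shows that $\tilde\phi_0/\phi^\circ$ is a non-zero holomorphic section of a bundle
of degree zero. This proves the claim.

If $k=0$ it follows that $\tilde t=t$, and that $F=\pm1$ by normalisation. The same argument
gives $\tilde\phi_1=\pm\phi_1$. Hence $\tilde\lambda=\pm\lambda$ and the two data coincide.

For general $k$, (\ref{divisor}) gives
$\log\|F(z)/F(-z)\|=2\sum_p\big(G(z-p)-G(z+p)\big)$. At $z=\tilde z_i$, with a singular term
omitted if there is one, this is $o(|k|)+O(1)$ by (\ref{sums}). If $k_i\geq0$ then
$\tilde z_i\in\cP_0$ and $\tilde b_i=c^0_{\tilde z_i}F(\tilde z_i)/F(-\tilde z_i)$. If $k_i<0$ then
$-\tilde z_i\in\cP_0$ and $\tilde b_i=\res_{\tilde z_i}F/(c^0_{-\tilde z_i}F'(-\tilde z_i))$. In
both cases (\ref{r1}), (\ref{r3}) and (\ref{sums}) give
\[
 \log\|\tilde b_i\|=\log\|b_i\|-2\gamma k_i+o(|k|)+O(1),
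\]
with errors that are uniform on $\mathcal D$ and independent of $R$. So any two members of a
class have $|k_i|\leq R/\gamma+o(R)$ for all $i$. The multiplicity is therefore at most
\[
 (g-1)!\,(2R/\gamma)^{g-1}(1+o(1)).
\]

The Lebesgue measure of the part of $\mathcal D$ with exponent in $d\gamma$ is
$\frac\pi2|E|\,|\mathcal K_\nu|(4\pi R)^{g-1}d\gamma$. Apply the area formula with Proposition
\ref{Jacobian}, and let $R\to\infty$. The image has measure at least
\[
 2\pi|E|\,|\mathcal K_\nu|\int_I\frac{(2\pi\gamma)^{g-1}}{(g-1)!}\,d\gamma .
\]
Now let $\nu\to\infty$ and let $I$ increase to $(0,\Gamma)$.
\end{proof}

\section{The System with a Torsion Step}

Choose points $\delta_n\to\delta$ of order $n$ in $E$, where $n$ runs through the odd primes.
In this section $\iota_1$ and $A$ are formed with $\delta_n$, but $\gamma$ and $\Theta_a$ still
refer to $\delta$. The involutions generate a dihedral group of order $2n$. Let
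$x:E\to\PP^1$ be the quotient map and put $y=dx/dz$. Then $y^2$ is a quartic in $x$ whose
zeros are the branch values. We write sections of $\cO(k)$ on $\PP^1$ as polynomials of
degree $k$.

The product $M=A_n$ over a period takes values in $x^*\cO(d)$, the tensor product of the
$2n$ pull-backs of $\cL$. Since $A(-z-\delta_n)=\adj A(z)$,
\[
 M(z+\delta_n)A(z)=A(z)M(z),\qquad M(-z)=\adj M(z).
\]
Hence $\tr M=f(x)$ and $\det M=h(x)$ are polynomials of degrees $d$ and $2d$, and $h$
depends only on $\Delta$. At a fixed point of $\iota_0$ the factors of $M$ cancel in pairs
from the middle outwards, leaving a scalar which depends only on $\Delta$. As $n$ is odd,
every zero of $y$ is a translate of such a point by a multiple of $\delta_n$. Therefore
\[
 f=f_0+y^2P,\qquad f^2-4h=y^2Q,
\]
with $f_0$ independent of $B$, $P=\sum_{k=0}^{g-1}P_kx^k$, and $Q$ of degree $2g+2$.

We first check that, for almost all $a$, the polynomial $f^2-4h$ has distinct zeros for
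almost all $B\in\cM(a)$. This is a Zariski open condition on the vector space of all
matrices of sections of $\cL$, so by Fubini's theorem one example suffices. Take
$B=\Theta_a(\kappa,t,\mathbf z,\mathbf b)$ with generic $(t,\mathbf z)$, in the limit
(\ref{limit}). Then $e^{-\kappa}B$ tends to $\prod_i\theta(z-z_i)\,\phi_1\phi_0^T$, where the
entries of $\phi_\ep$ form a basis of $H^0(\cL_\ep)$. For this matrix of rank one, $\tr M$ is a
non-zero constant times the product of the $n$ translates of
\[
 \theta(2z)\,\theta(2z-\delta_n)\prod_i\theta(z-z_i)\theta(z+z_i).
\]
So $e^{-2n\kappa}f$ tends to a polynomial with $d$ simple zeros, at none of which $h$
vanishes. For large $\Re\kappa$ the equations $f=\pm2\sqrt h$ have two distinct roots near each
of them, as required.

When the zeros are distinct, the curve $C:v^2=Q(x)$ is smooth of genus $g$, with
holomorphic differentials $\omega_k=x^kdx/v$, $0\leq k<g$. The eigenvalues of $M$ are
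$w=(f\pm yv)/2$.

\begin{proposition}\label{fibres}
Suppose that $f^2-4h$ has distinct zeros. The corresponding level set of $P$ in $\cM(a)$
is identified with an open subset of the Jacobian of $C$. For $\xi\in H^1(C,\cO)$ the
velocity $\partial_\xi$ of the translation flow satisfies
\begin{equation}\label{flow}
 \Omega(\partial_\xi,\cdot)=-\sum_k(\xi,\omega_k)\,dP_k ,
\end{equation}
where $(\xi,\omega)=\frac1{2\pi i}\oint\xi\omega$ is the Serre pairing.
\end{proposition}

\begin{proof}
The matrices $M_0=(2M-f)/y$ and $M_1=BM_0B^{-1}$ are holomorphic, since $BMB^{-1}$ is a
cyclic rearrangement of the product defining $M$. They are traceless, $M_\ep^2=Q$, and
$M_\ep\circ\iota_\ep=M_\ep$. We use the spectral correspondence \cite{BNR}: vector bundles
with a twisted endomorphism having a given smooth spectral curve correspond, by direct
image, to line bundles on that curve. Let $\tilde C=C\times_{\PP^1}E$. Then $(\cO^2,M_\ep)$
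on $E/\iota_\ep\cong\PP^1$ corresponds to a line bundle $L_\ep$ on $\tilde C/\iota_\ep$, and $B$
corresponds to a map $L_0\to L_1\otimes\cL$ on $\tilde C$. This map has one simple zero over
each $a_j$. The leftmost factor of $M$ is $\adj B(z)$, so $M$ acts on $\ker B(a_j)$ by its
trace. Hence the zero is the point $w=f$, which depends only on $P$.

Let a second point of the level set have bundles $L'_\ep$. The ratio of the two maps
identifies $L_0'L_0^{-1}$ with $L_1'L_1^{-1}$ on $\tilde C$. This bundle thus carries lifts of
$\iota_0$ and $\iota_1$ which act trivially at fixed points. The $n$th power of their product
acts as $w/w=1$. So the bundle descends to a bundle of degree zero on $C$. If that bundle
is trivial, the two matrices differ by constant left and right factors, which can be
scaled into $SL_2$. Conversely, twisting $L_0$ and $L_1$ by a bundle on $C$ close to the
trivial one keeps their direct images trivial, and gives a point of the level set. This
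proves the first statement.

Represent $\xi$ by a cocycle $\psi(x)v$ over a circle in $\PP^1$ avoiding the branch values
and the $x(a_j)$. Write $Y_\ep=\psi M_\ep=Y_\ep^+-Y_\ep^-$, with $Y_\ep^\pm$ traceless,
$\iota_\ep$-invariant and holomorphic over the inside and outside of the circle. Then
$\partial_\xi B=BY_0^\pm-Y_1^\pm B$, and (\ref{Omega}) gives
\[
 \Omega(\partial_\xi,\partial')=\frac1{2\pi i}\oint F(z)\,dz,\qquad F=\tr(Y_0B^{-1}\partial'B),
\]
the contour being the preimage of the circle in $E$. Differentiate the product $M$ factor
by factor, and also use $\partial'\log w=\pm y\,\partial'P/v$. This gives
\[
 \sum_{k=0}^{n-1}\big(F(-z-k\delta_n)-F(z+k\delta_n)\big)=\tr(Y_0M^{-1}\partial'M)
 =2\psi\,y\,\partial'P .
\]
Integrating, we get $-2n\oint F\,dz=2n\oint2\psi\,\partial'P\,dx$, which is (\ref{flow}).
\end{proof}

\begin{proposition}\label{upper}
For almost every $a$ and every $\Gamma>0$ we have
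$\mu\{\gamma<\Gamma\}\leq(2\pi|E|\Gamma)^g/g!$.
\end{proposition}

\begin{proof}
Let $\mathcal U_n$ be the set of $B$ for which both eigenvalues of $M(z)$ have norm at most
$e^{n(\Gamma+m)}$ for all $z$. Suppose that $\gamma(B)<\Gamma'<\Gamma$. For a continuous
subadditive cocycle over a uniquely ergodic map, the upper bound in the subadditive
ergodic theorem is uniform \cite{Fu}. So with step $\delta$ there is a $k$ for which
$\sup\|A_k\|<e^{k(\Gamma'+m)}$. This inequality persists for $\delta_n$ close to $\delta$, and
hence $B\in\mathcal U_n$ for all large $n$. By Fatou's lemma it is enough to prove the bound
for $\mu(\mathcal U_n)$.

The flows of Proposition \ref{fibres} act locally freely and $\Omega$ is non-degenerate, so
$P$ is a submersion where $f^2-4h$ has distinct zeros. In the coordinates
$(\xi,\omega_k)$ the Jacobian is $\CC^g$ modulo the periods of the $\omega_k$. Thus
(\ref{flow}) and Jacobi inversion give
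\begin{equation}\label{Andreief}
 \mu(\mathcal U_n)\leq\frac1{g!}\int_{P(\mathcal U_n)}|dP|^2\int_{C^g}
 \big|\det[\omega_k(p_i)]\big|^2 .
\end{equation}

Let $E'=E/\delta_n\ZZ$. The curve $w+h/w=f$ over $E'$ is a double cover of $C$. As $P$
varies we have
\[
 dz\wedge d\log w=\sum_k\omega_k\wedge dP_k
\]
on the family of these curves. So the integrand of (\ref{Andreief}), lifted to the covers,
is $\prod_i|dz_i\wedge d\log w_i|^2$, where $(z_i,w_i)$ now denotes the point over $p_i$.
Wherever the determinant is non-zero these $g$ points determine $P$ by linear
interpolation. Each of them lies in the region
\[
 \|h(z)\|\,e^{-n(\Gamma+m)}\leq\|w\|\leq e^{n(\Gamma+m)},\qquad z\in E' .
\]
If $\mathcal U_n$ is not empty this annulus is non-empty for every $z$. Since
$\langle\log\|h\|\rangle=2nm$, the region has volume
$2\pi\cdot2n\Gamma\cdot|E|/n=4\pi|E|\Gamma$. Allowing for the double covers,
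$\mu(\mathcal U_n)\leq2^{-g}(4\pi|E|\Gamma)^g/g!$.
\end{proof}

We return to the step $\delta$ and compare the two bounds.

\begin{theorem}\label{main}
Let $g\geq1$ and let $\delta$ be Diophantine. For almost every $a\in\CC^{2g+6}$, almost every
$B\in\cM(a)$ has the following properties.
\begin{enumerate}
\item $B=\Theta_a(\kappa,t,\mathbf z,\mathbf b)$ for some regular spectral data.
\item The solution $T^NB$ of the elliptic Garnier system exists for all $N\in\ZZ$. It is
given by (\ref{basis}) and (\ref{B}), with $a_1,a_2$ increased by $N\delta$, with
$\kappa,\mathbf z$ constant, and with $t(N),b_i(N)$ as in (\ref{solution}).
\item The Oseledets projections of (\ref{Lax}) are Borel functions. Their poles form
$2g+6$ progressions $p+\delta\ZZ$, where $p$ is one of the $\pm z_i$ or a fixed point of
$\iota_0$ or $\iota_1$. Along each of them (\ref{Lax}), normalised to have determinant one,
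has a non-zero solution with $\|Y(p+k\delta)\|\leq e^{-\gamma|k|+o(|k|)}$, where
$\gamma=\gamma(B)>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{construct} the image of the regular data with $\gamma<\Gamma$ lies in
$\{B:\gamma(B)<\Gamma\}$. By Propositions \ref{lower} and \ref{upper} the two sets have the
same finite measure. Letting $\Gamma\to\infty$ proves (1).

Part (2) follows by iterating Proposition \ref{evolve}. The data which fail to be regular
for some $N$ form a null set, because (\ref{solution}) preserves Lebesgue measure. The image
of this set is null by Proposition \ref{Jacobian}.

For (3), the projections are $(1\pm S)/2$. By (\ref{local}) the residue of $S$ at $\pm p$,
$p\in\cP_0$, is non-zero and nilpotent, with norm
$2\|c^0_p\|\,\|\phi_0(-p)\|^2/\|W_0(p)\|$. By (\ref{sep}) and (\ref{decay}) this is at most
$e^{-\gamma|p|+o(|p|)}$. The matrix of (\ref{Lax}) is invertible on $\cS$, and it conjugates
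the residue at $p$ to the residue at $p+\delta$. A non-zero nilpotent matrix has the form
$Y\det[Y,\cdot\,]$, with $Y$ unique up to sign, and conjugation by $SL_2$ acts linearly on $Y$.
So these vectors, with suitable signs, solve the normalised equation. The estimate follows
from $|p+k\delta|=2|k|+O(1)$.
\end{proof}

\section{Concluding Remarks}

Propositions \ref{evolve} and \ref{Jacobian}, with Theorem \ref{main}, show that $T$
preserves both $\mu$ and $\gamma$. The dynamics therefore takes place on the sets
$\{\gamma<\Gamma\}$, which have finite volume. The constants $z_i$ are not single-valued
integrals, since $B$ determines only their orbits, and these are dense in $E$. For
$g\geq2$ we do not know whether $T$ is ergodic on the level sets of $\gamma$. By
(\ref{solution}) this is now a question about explicit products of theta functions.

The theorem says nothing about a null set of parameters or of initial conditions. In
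particular it does not cover the $N$-fold integrals themselves, for which $B$ is
triangular. It would be of interest to describe the exceptional initial conditions, and
to know how far the Diophantine condition can be relaxed. For $g=1$ the examples of Filip
and Tosatti \cite{FT} suggest that some arithmetic condition is needed.

\end{document}
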